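\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{ques*}{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\UU}{\mathbb U}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qc}{\mathbb Q^{\mathrm c}}
\newcommand{\kc}{k^{\mathrm c}}
\newcommand{\BG}{\mathbb G_{\mathrm m}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\vol}{vol}

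\title[A Loxton theorem for the Weil height]
{A Loxton theorem for the Weil height and points of bounded height over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put $\lambda(N)=\sum_{p\mid N}(\log p)/p$. We prove that an element of $\QQ(\zeta_N)$ of Weil height at most $H$ is a quotient of two sums of roots of unity, whose lengths are bounded in terms of $H$ and $\lambda(N)$. The bound is therefore uniform over all prime powers $N$, and over sets of integers of density arbitrarily close to one. It follows that on a projective variety the points of bounded height over such fields are parametrized by the torsion points of finitely many tori. In particular they can be Zariski dense only on a unirational variety. Loxton's theorem is the corresponding statement for algebraic integers of bounded house.
\end{abstract}

\maketitle

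\section{Introduction}
\subsection{Bounded house and bounded height}
Write $\UU$ for the group of roots of unity, $\kc=k(\UU)$ for the cyclotomic closure of a number field $k$, and $h$ for the absolute logarithmic Weil height. The house of an algebraic number is the largest modulus of its conjugates. Much of Diophantine geometry over $\kc$ rests on the following result.

\begin{theorem*}[Loxton \cite{Lox}]
For every $A$ there is an $n$ such that each algebraic integer in $\Qc$ of house at most $A$ is a sum of at most $n$ roots of unity.
\end{theorem*}

Dvornicich and Zannier \cite{DZ} used it to turn questions about cyclotomic points into questions about torsion points of tori. Ostafe \cite{Ost} and Chen \cite{Chen} applied their method to orbits of rational functions, and Ji, Xie and Zhang \cite{JXZ} to affine varieties. A finer classification of integers of bounded house is given in \cite{BDKM}.

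The method needs points with bounded denominator and bounded house. This is why the results of \cite{Ost,Chen} on orbits require a superattracting fixed point at infinity. For a general rational function, and in most other Diophantine problems, one only has a bound for the height.

Points of sufficiently \emph{small} height are well understood. The Weil height was treated by Amoroso--Dvornicich \cite{AD} and Amoroso--Zannier \cite{AZ}, and canonical heights by Ferraguti--Pagano \cite{FP}; see also \cite{JSX}. Above the threshold of these theorems we know of no structural result. There are criteria for particular infinite extensions to have finitely many elements of bounded height \cite{BZ,Wid}. Harris and Yin \cite{HY} bound the number of units and of integers of bounded height in $\QQ(\zeta_q)$ for prime powers $q$; their bound for integers is exponential.

\begin{ques*}
Given an arbitrary $H$, what are the elements of height at most $H$ in a cyclotomic field?
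\end{ques*}

\subsection{Summary of results}
For a set $P$ of primes put
\[ \lambda(P)=\sum_{p\in P}\frac{\log p}{p}, \]
and let $\lambda(N)$ be this sum over the primes dividing $N$. A quotient of two sums of at most $n$ roots of unity has height at most $\log n$. Our main theorem is a converse.

\begin{theorem}\label{thm:main}
For all $H,\Lambda$ there is an $n$ with the following property. If $\lambda(N)\le\Lambda$, then every $\alpha\in\QQ(\zeta_N)$ with $h(\alpha)\le H$ can be written as
\[ \alpha=\frac{\xi_1+\dots+\xi_r}{\xi'_1+\dots+\xi'_s},\qquad r,s\le n, \]
where the $\xi_j$ and $\xi'_j$ are roots of unity in $\QQ(\zeta_N)$.
\end{theorem}

The hypothesis $\lambda(N)\le\Lambda$ holds for every $N$ with at most $\Lambda$ distinct prime factors. It also holds on a set of lower density at least $1-1/\Lambda$, because the mean of $\lambda(N)$ is $\sum_p(\log p)/p^2<1$. We expect that it can be dropped, but we have not proved this: our argument says nothing about conductors such as $N=m!$. The bound $n$ is not effective.

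Counting the possible expressions gives a polynomial bound.

\begin{corollary}
If $\lambda(N)\le\Lambda$, then $\QQ(\zeta_N)$ has at most $(2N+1)^{2n}$ elements of height at most $H$, where $n=n(H,\Lambda)$.
\end{corollary}

The main geometric consequence is the following.

\begin{corollary}\label{cor:unirational}
Let $Z$ be a geometrically integral projective variety over a number field $k$. The following are equivalent.
\begin{itemize}
\item For some $\Lambda$, there is a Zariski dense set of points of bounded height on $Z$, each defined over a field $k(\zeta_N)$ with $\lambda(N)\le\Lambda$.
\item The variety $Z$ is unirational over $\kc$.
\end{itemize}
\end{corollary}

For example, points of bounded height over $k(\mu_{p^\infty})$ are never Zariski dense on a K3 surface or on a positive-dimensional variety of general type.

\subsection{Outline}
Section~\ref{sec:full} states the results on varieties and on the Northcott property, and Section~\ref{sec:background} collects the tools. The proof of Theorem~\ref{thm:main} treats a sequence of numbers of bounded height as a single element $\alpha$ of a field on which the Frobenius elements $\sigma_p$ act. Section~\ref{sec:frob} shows that $\sigma_p\alpha$ behaves like a function of $p$ times the degree of $\alpha$. Section~\ref{sec:fg} deduces that the conjugates of $\alpha$ generate a finitely generated field with commuting lifts of Frobenius. Section~\ref{sec:torus} shows that this field comes from a torus. Section~\ref{sec:apps} proves the applications.

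Several ideas come from elsewhere. The use of Frobenius congruences at many primes goes back to Dobrowolski \cite{Dob}, and divergent sums over primes are the basis of \cite{BZ}. The congruence is played against equidistribution in \cite{FP}. Our field of sequences is a globally valued field in the sense of \cite{GVF}. That commuting lifts of Frobenius should have a toric origin is a theme of Borger \cite{Bor}. The divided differential of a lift of Frobenius is used in \cite{MS,AWZ}.

\section{Full statement of results on points of bounded height}\label{sec:full}

\begin{definition}
For a projective variety $Z\subseteq\PP^r$ over a number field $k$, let $Z(H,\Lambda)$ be the set of points of $Z$ of height at most $H$ that are defined over some $k(\zeta_N)$ with $\lambda(N)\le\Lambda$.
\end{definition}

\begin{theorem}\label{thm:varieties}
There are finitely many rational maps $\rho_j\colon\BG^{d_j}\dashrightarrow Z$ over $\kc$, with $d_j\ge0$, such that every point of $Z(H,\Lambda)$ is the value of some $\rho_j$ at a torsion point of its domain of definition. In particular $Z(H,\Lambda)$ is finite if $Z$ contains no rational curve over $\ol k$.
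\end{theorem}

\begin{remark}
Let $f\in k(x)$ have degree at least $2$. The points whose orbit under $f$ contains a number of height at most $H$ have height at most $H+O_f(1)$. So Theorem~\ref{thm:varieties} parametrizes all such points over these fields, with no assumption on $f$. This is the step for which \cite{Ost,Chen} use Loxton's theorem.
\end{remark}

A field of algebraic numbers has the \emph{Northcott property} if its subsets of bounded height are finite. For the fields we consider, the only obstruction comes from roots of unity.

\begin{theorem}\label{thm:northcott}
Let $L/\QQ$ be an abelian extension whose set $P$ of ramified primes has $\lambda(P)<\infty$. Then $L$ has the Northcott property if and only if, for every $D$, only finitely many roots of unity have degree at most $D$ over $L$.
\end{theorem}

\section{Background}\label{sec:background}
\subsection{Tools from arithmetic geometry and dynamics}
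Both parts of the first theorem can be found in \cite{DZ}; see also \cite[\S3.1]{Chen}.

\begin{theorem}\label{thm:dz}
\begin{enumerate}
\item The Zariski closure of a set of torsion points of $\BG^d$ is a finite union of torsion cosets.
\item Let $V$ be an affine variety, irreducible over $\Qc$, and let $\pi\colon V\to\BG^d$ be a morphism of finite degree over $\Qc$. If the torsion points in $\pi(V(\Qc))$ are Zariski dense, there is a birational map $\rho\colon\BG^d\dashrightarrow V$ over $\Qc$ such that $\pi\circ\rho$ is an isogeny.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite{AZ}}]\label{thm:az}
For every $D$ there is a $c>0$ such that a nonzero number of degree at most $D$ over $\Qc$ and height less than $c$ is a root of unity.
\end{theorem}

The next result is Zhang's inequality \cite[Theorem 1.10]{Zha} for a hypersurface, whose normalized height is the logarithmic Mahler measure $m(G)$ of its equation \cite{DP}.

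\begin{theorem}\label{thm:zhang}
Let $G\in\ZZ[y_0,\dots,y_d]$ be irreducible. If the points of height at most $H$ are Zariski dense in $\{G=0\}$, then $m(G)\le(d+1)H\deg G$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{DNT}}]\label{thm:dnt}
Let $\psi$ be a dominant rational self-map of a smooth complex projective variety of dimension $d$. If its topological degree exceeds its $(d-1)$-st dynamical degree, then its repelling periodic points are Zariski dense.
\end{theorem}

\begin{theorem}[Bost]\label{thm:bost}
Let $\nabla$ be an integrable connection on a trivial vector bundle over a smooth affine variety $X$ of dimension $d$ over a number field, and let $o$ be a rational point. Assume the following.
\begin{itemize}
\item There is a set $P$ with $\lambda(P)<\infty$ such that the $p$-curvature of $\nabla$ vanishes at all primes above each $p\notin P$.
\item For some complex embedding there is a local biholomorphism $\phi\colon(\CC^d,0)\to(X,o)$ such that the coordinates of $\phi$, and those of the horizontal sections at $o$ composed with $\phi$, extend meromorphically to $\CC^d$.
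\end{itemize}
Then the horizontal sections at $o$ are algebraic.
\end{theorem}
\begin{proof}
Apply \cite[Theorem 3.4]{Bost} to the formal horizontal leaf through a rational frame at $o$. That theorem requires the logarithms of the $\fp$-adic sizes of the leaf to be summable, and the leaf to be parametrized by a Liouville manifold. By \cite[Proposition 3.9]{Bost} the logarithm of the size is $O((\log p)/p)$ in general, and $O((\log p)/p^2)$ when the $p$-curvature vanishes. So the first condition holds. The second holds because the complement of an analytic hypersurface in $\CC^d$ is a Liouville manifold.
\end{proof}

\subsection{A field of sequences}\label{sec:setup}
Fix $H\ge1$, a sequence $N_i$ with $\lambda(N_i)\le\Lambda$, and a nonprincipal ultrafilter on the indices. ``For most $i$'' and all limits in $i$ refer to this ultrafilter. Put $L_i=\QQ(\zeta_{N_i})$. Let $F$ be the subfield of the ultraproduct of the $L_i$ formed by the $\beta=(\beta_i)$ with
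\[ h(\beta):=\lim h(\beta_i)<\infty. \]

Let $\cP$ be the set of primes $p$ with $\log p>10^6H$ and $p\nmid N_i$ for most $i$. Its complement has finite $\lambda$. For $p\in\cP$ the Frobenius elements define an automorphism $\sigma_p$ of $F$. These automorphisms commute and preserve $h$. For $P\subseteq\cP$ let $\Gamma_P$ be the monoid generated by $P$, and define $\sigma_m$ multiplicatively for $m\in\Gamma_\cP$.

For a place $v\mid p$ of $L_i$, normalized by $|p|_v=1/p$, we have
\begin{equation}\label{eq:cong}
|\sigma_p\beta_i-\beta_i^p|_v\le1/p\quad\text{if }|\beta_i|_v\le1.
\end{equation}
Since $p$ is unramified, the proportion of $v\mid p$ with $|\beta_i|_v>1$ is at most $h(\beta_i)/\log p$.

If $u_1,\dots,u_r\in F$ are linearly independent over $\QQ$, so are their components for most $i$. Indeed, by Cramer's rule applied to conjugates, the coefficients of a shortest relation among the components have bounded height, so a single relation would hold for most $i$. Thus any finite-dimensional $\QQ$-subspace of $F$ may be viewed inside a suitable $L_i$, with given heights and proportions as close to their limits as we wish. We do this without comment. There are then $\tau_1,\dots,\tau_r\in\mathrm{Gal}(L_i/\QQ)$ with
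\begin{equation}\label{eq:det}
\det(\tau_lu_j)\ne0,
\end{equation}
and we shall apply the product formula to this determinant.

\subsection{Estimates on degrees}
Here the ground field $\QQ$ may be replaced by any field; we shall also use finite fields. A \emph{weight} is a finite formal sum $n=\sum n_\beta[\beta]$ with $\beta\in F$ and real $n_\beta\ge0$. Its \emph{cost} is $c(n)=\sum n_\beta h(\beta)$. We identify a finite set $B$ with the weight $\sum_{b\in B}[b]$.

Let the support of $n$ have transcendence degree $d$. Let $S$ be a finite set containing the support and algebraic over it. For an integral weight $n'$ on $S$, let $U(n')$ be the $\QQ$-span of the monomials $\prod\beta^{j_\beta}$ with $0\le j_\beta\le n'_\beta$. Then $\dim U(n')$ is the Hilbert function of a subvariety of $(\PP^1)^S$. Once all $n'_\beta$ exceed some $t_0$, it is a polynomial of total degree $d$ and of degree at most one in each variable. Its leading form is
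\[ \vol(n)=\sum_B[\QQ(S):\QQ(B)]\prod_{b\in B}n_b=\frac{M_n^d}{d!},\qquad M_n=\sum n_\beta D_\beta. \]
Here $B$ runs over the transcendence bases contained in $S$, and $D_\beta$ is the polar divisor of $\beta$ on a normal projective model on which all $\beta\in S$ are morphisms to $\PP^1$.

\begin{definition}
The \emph{degree} of $\gamma\in S$ with respect to $n$ is
\[ \partial_n(\gamma)=\frac{\partial\log\vol(n)}{\partial n_\gamma}=d\,\frac{D_\gamma\cdot M_n^{d-1}}{M_n^d}. \]
It does not depend on $S$. If $\gamma$ is transcendental over the support of $n$, put $\partial_n(\gamma)=\infty$. For a tuple $x$ put $\partial_n(x)=\sum_j\partial_n(x_j)$.
\end{definition}

If $B$ is algebraically independent and $G(y,B)$ is the irreducible polynomial of $\gamma$, then $\partial_B(\gamma)=\sum_b\deg_bG/\deg_yG$. The degree vanishes only on constants, and $\partial_{\sigma n}(\sigma\gamma)=\partial_n(\gamma)$ for any field embedding $\sigma$.

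\begin{lemma}\label{lem:deg}
\begin{enumerate}
\item We have $n_\beta\partial_n(\beta)\le1$, and both $\partial_n(\beta\pm\gamma)$ and $\partial_n(\beta\gamma)$ are at most $\partial_n(\beta)+\partial_n(\gamma)$.
\item Let $n'=n+t[\beta]$ with $t>0$. Then $1/\partial_{n'}(\beta)=1/\partial_n(\beta)+t$ and $\partial_{n'}(\gamma)\le2\partial_n(\gamma)$. If $\partial_n(\beta)$ is finite, then
\[ \partial_{n'}(\gamma)\vol(n')\le(1+2t\,\partial_n(\beta))\,\partial_n(\gamma)\vol(n). \]
\item If $\partial_n(\gamma)$ is finite, then $\partial_n(\gamma)M_n-D_\gamma$ is pseudo-effective. Hence for every weight $n'$,
\[ \partial_{n'}(\gamma)\le\partial_n(\gamma)\sum n_\beta\,\partial_{n'}(\beta). \]
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim of (1) follows from the formula for $\vol$. The second holds because polar divisors are subadditive and $M_n$ is nef.

In (2), if $\beta$ is transcendental over the support, the volume is simply multiplied by $t$. Otherwise $\vol(n')=(1+t\partial_n(\beta))\vol(n)$. The function $\log\vol$ is concave \cite[\S1.6]{Laz}, and the diagonal entries of its Hessian are $-\partial_n(\beta)^2$. So the off-diagonal entries are at most $\partial_n(\beta)\partial_n(\gamma)$, which says that
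\[ \frac{\partial^2\vol}{\partial n_\beta\,\partial n_\gamma}\le2\,\partial_n(\beta)\partial_n(\gamma)\vol. \]
(This is the Rayleigh inequality of \cite{BH}.) The claims follow because $\vol$ is affine in $n_\beta$.

For (3), let $U=U(\lfloor\nu n\rfloor+t_0S)$ with $\nu\to\infty$. The codimension of $U\cap\gamma^{-1}U$ in $U$ is $\dim(U+\gamma U)-\dim U=(\partial_n(\gamma)+o(1))\dim U/\nu$. Hence
\begin{equation}\label{eq:folner}
\operatorname{codim}_U(U\cap\gamma^{-s}U)\le(\partial_n(\gamma)+o(1))\frac s\nu\dim U.
\end{equation}
For $s/\nu$ slightly less than $1/\partial_n(\gamma)$, it follows that $\gamma^s$ is a quotient of two elements of $U$. Then $\nu M_n+O(1)-sD_\gamma$ is linearly equivalent to an effective divisor. Divide by $s$, let $\nu\to\infty$, and intersect with the appropriate power of $M_{n'}$.
\end{proof}

\section{Proof of the estimates on Frobenius conjugates}\label{sec:frob}
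\subsection{Growth of degrees}
Modulo $p$, the element $\sigma_p\beta$ has $p$ times the degree of $\beta$. The next proposition says that this is nearly true in characteristic zero.

\begin{proposition}\label{prop:growth}
Let $n$ be a weight and let $\beta\in F$ have $h(\beta)\le H$.
\begin{enumerate}
\item Suppose $0<\partial_n(\beta)<\infty$ and $0<\eps\le1/8$. If a finite set $P\subseteq\cP$ satisfies $\eps^3\lambda(P)>24(c(n)\partial_n(\beta)+H)$, then for some $p\in P$,
\[ \partial_n(\sigma_p\beta)>(1-4\eps)\,p\,\partial_n(\beta). \]
\item Let $Q$ be a power of $q\in\cP$ and let $\delta>0$. If $Q\partial_n(\beta)\le\delta$ and $\log q>800(c(n)\delta+H)$, then $\partial_n(\sigma_Q\beta)\le8\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first make a construction that needs only $0<\partial_n(\beta)<\infty$ and $0<\eps\le1/2$. Let $S$ contain all elements that will occur. Let $\nu\to\infty$, and let $T$ be an even integer with $T\sim\eps\nu/\partial_n(\beta)$. For $0\le t\le T$ put
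\[ n(t)=\lfloor\nu n\rfloor+t_0S+t[\beta],\qquad U_t=U(n(t)). \]
Then $\dim U_t=r_0+tr$, where $r\sim\partial_n(\beta)r_0/\nu$, so that $Tr\sim\eps r_0$. By Lemma~\ref{lem:deg}(2), for $\gamma\in S$ the number $r_t(\gamma)=\dim U(n(t)+[\gamma])-\dim U_t$ satisfies
\begin{equation}\label{eq:rt}
r_t(\gamma)\le\bigl((1+2\eps)\partial_n(\gamma)+o(1)\bigr)r_0/\nu
\end{equation}
uniformly in $t$.

Choose a monomial basis $\mathcal B_0$ of $U_0$, and a subset $\mathcal C\subseteq\mathcal B_0$ such that $\mathcal B_0\cup\beta\mathcal C$ is a basis of $U_1$. The set $\mathcal B_t=\mathcal B_0\cup\beta\mathcal C\cup\dots\cup\beta^t\mathcal C$ spans $U_t$ and has $r_0+tr$ elements, so it is a basis.

View these spaces inside $L=L_i$. Fix $p\in\cP$ and let $\cO$ be the semilocal ring of $L$ at $p$. Write each $\gamma\in S$ as $X_\gamma/Y_\gamma$ with coprime $X_\gamma,Y_\gamma\in\cO$. For an integral weight $n'$ put $Y^{n'}=\prod Y_\gamma^{n'_\gamma}$ and
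\[ U^\circ(n')=\{u\in U(n'):Y^{n'}u\in\cO\}. \]
Let $\ol U(n')$ be the image of $Y^{n'}U^\circ(n')$ in $\cO/p$. Its dimension over $\FF_p$ is $\dim U(n')$. Multiplication by $X_\gamma$ or $Y_\gamma$ maps it into $\ol U(n'+[\gamma])$. We write $U_t^\circ$ and $\ol U_t$ when $n'=n(t)$.

Let $g_{p,t}\ge0$ be the length of $U_t^\circ/\ZZ_{(p)}\mathcal B_t$, and let $j_{p,t}$ be the length of $U_{t+1}^\circ/(U_t^\circ+\beta U_t^\circ)$. Counting dimensions shows that
\[ 0\to U_{t-1}^\circ\to U_t^\circ\oplus U_t^\circ\to U_t^\circ+\beta U_t^\circ\to0 \]
is exact, where the maps are $u\mapsto(\beta u,-u)$ and $(u,u')\mapsto u+\beta u'$. The elements $(\beta u,-u)$ for $u\in\mathcal B_{t-1}$, $(u,0)$ for $u\in\mathcal B_t$, and $(0,u)$ for $u\in\beta^t\mathcal C$ form a basis of $U_t\oplus U_t$. It has determinant $\pm1$ relative to two copies of $\mathcal B_t$. Therefore
\[ g_{p,t+1}-2g_{p,t}+g_{p,t-1}=j_{p,t}, \]
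and so $g_{p,0}+g_{p,T}\ge\sum_{t=1}^{T-1}\min(t,T-t)j_{p,t}$.

Form the determinant \eqref{eq:det} for $\mathcal B_t$. Each monomial in $\mathcal B_t$ is bounded at a place $v$ by $\prod\max(1,|\gamma|_v)^{n(t)_\gamma}$. At every place above $p$, passing to a basis of $U_t^\circ$ improves the resulting bound for the determinant by the factor $p^{-g_{p,t}}$. For any finite $P\subseteq\cP$, the product formula gives
\[ \sum_{p\in P}g_{p,t}\log p\le\bigl(c(n(t))+O(\log\nu)\bigr)\dim U_t. \]
Adding the cases $t=0$ and $t=T$, we obtain for large $\nu$
\begin{equation}\label{eq:key}
\sum_{p\in P}\log p\sum_{t=1}^{T-1}\min(t,T-t)\,j_{p,t}\le3r_0T\Bigl(\frac{c(n)\partial_n(\beta)}{\eps}+H\Bigr).
\end{equation}
To bound $j_{p,t}$ from below we use that it is at least the codimension of $X\ol U_t+Y\ol U_t$ in $\ol U_{t+1}$, where $X=X_\beta$ and $Y=Y_\beta$.

(1) Suppose the conclusion fails for all $p\in P$. By \eqref{eq:rt}, $r_t(\sigma_p\beta)\le(1-2\eps)pr$ for large $\nu$. Let $A_s$ be the span of the monomials of degree $s$ in $X,Y$. For $p\le t\le T-p$,
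\[ A_{2p}\ol U_{t-p}\subseteq X^p\ol U_t+Y^p\ol U_t. \]
Modulo $p$, the pair $(X^p,Y^p)$ is a unit multiple of $(X_{\sigma_p\beta},Y_{\sigma_p\beta})$. So the right side has dimension at most $\dim U_t+r_t(\sigma_p\beta)$. The codimension of $A_{2p}\ol U_{t-p}$ in $\ol U_{t+p}$ is thus at least $2\eps pr$.

On the other hand $A_{l+1}\ol U_s$ has codimension at most $(l+1)j_{p,s}$ in $A_l\ol U_{s+1}$. So the same codimension is at most $2p\sum_{s=t-p}^{t+p-1}j_{p,s}$. Hence any $2p$ consecutive $j_{p,s}$ have sum at least $\eps r$. The inner sum in \eqref{eq:key} is then at least
\[ (1-o(1))\frac{T^2}{4}\cdot\frac{\eps r}{2p}=(1-o(1))\frac{\eps^2r_0T}{8p}. \]
This gives $\eps^3\lambda(P)\le24(c(n)\partial_n(\beta)+H)$, a contradiction.

(2) Put $\gamma=\sigma_Q\beta$ and suppose $\partial_n(\gamma)>8\delta$. By Lemma~\ref{lem:deg}(2) there is a weight $n'=n+t[\gamma]$ with
\[ \partial_{n'}(\gamma)=8\delta,\qquad Q\partial_{n'}(\beta)\le2\delta,\qquad 8\delta\,c(n')\le8\delta\,c(n)+H. \]
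Make the construction for $n'$ and $\gamma$, with $\eps=1/2$ and $P=\{q\}$. Modulo $q$, the pair $(X_\gamma,Y_\gamma)$ is a unit multiple of $(X_\beta^Q,Y_\beta^Q)$. So $X_\gamma\ol U_t+Y_\gamma\ol U_t$ has dimension at most $\dim U_t+Qr_t(\beta)$. By \eqref{eq:rt}, $Qr_t(\beta)\le(1/2+o(1))r$. Hence $j_{q,t}\ge(1/2-o(1))r$, and the inner sum in \eqref{eq:key} is at least $(1-o(1))r_0T/16$. This gives $\log q\le48(16c(n)\delta+3H)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $P\subseteq\cP$ be finite with $\lambda(P)\ge10^5H$. For every tuple $x$ of elements of height at most $H$ and every weight $n$,
\[ \partial_n(x)\le\tfrac12\max_{p\in P}\partial_n(\sigma_px). \]
\end{lemma}
\begin{proof}
Shrink $P$ so that $10^5H\le\lambda(P)\le10^5H+1$. Since $\log p>10^6H$, we then have $\sum_P1/p\le1/4$. For a nonconstant entry $\beta$ of $x$ and $0<t\le1$, consider the weight
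\[ n(t)=t[\beta]+\sum_{p\in P}\frac1p[\sigma_p\beta]. \]
Its cost is at most $2H$, and $\partial_{n(t)}(\sigma_p\beta)\le p$. Proposition~\ref{prop:growth}(1) with $\eps=1/8$ shows that $\partial_{n(t)}(\beta)\ne2$. At $t=1$ this degree is at most $1$, so by continuity it is always less than $2$. Hence $\partial_{n(0)}(\beta)\le2$. Lemma~\ref{lem:deg}(3) now gives $\partial_n(\beta)\le2\sum_P\partial_n(\sigma_p\beta)/p$. Sum over the entries of $x$.
\end{proof}

\begin{proposition}\label{prop:rate}
Let $0<\eps\le1/8$, and let $P\subseteq\cP$ be finite with $\eps^3\lambda(P)\ge10^5H$. Define an additive function $\ell$ on $\Gamma_P$ by $\ell(p)=\log((1-4\eps)p)$. There is a constant $C$ with the following property. If $h(\beta)\le H$ and $Q>1$ is a power of a prime in $\cP$, then $\partial_n(\sigma_Q\beta)\le8$, where
\[ n=\sum_{m\in\Gamma_P,\ \ell(m)\le R}[\sigma_m\beta],\qquad R=\log Q+C\log\log Q. \]
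In particular $\sigma_Q\beta$ is algebraic over these $\sigma_m\beta$.
\end{proposition}
\begin{proof}
We may assume that $\beta$ is nonconstant. Put $\ell_0=\max_P\ell(p)$ and $K=H(R+1)^{|P|}$, so that $c(n)\le K$. For $\ell(m)\le R$ we have $\partial_n(\sigma_m\beta)\le1$. Repeated use of Lemma~\ref{lem:contract} gives
\[ \partial_n(\sigma_m\beta)\le1/K\quad\text{for }\ell(m)\le R':=R-\ell_0\lceil\log_2K\rceil. \]
For such $m$, Proposition~\ref{prop:growth}(1) yields $p\in P$ with $\partial_n(\sigma_{pm}\beta)\ge e^{\ell(p)}\partial_n(\sigma_m\beta)$. Start from $m=1$ and repeat until $R'-\ell_0<\ell(m)\le R'$. This gives $\partial_n(\beta)\le e^{\ell_0-R'}/K$, which is at most $1/(QK)$ if $C$ is large. Now apply Proposition~\ref{prop:growth}(2) with $\delta=1/K$.
\end{proof}

\subsection{Comparison with Gauss valuations}
Let $B\subseteq F$ be finite and algebraically independent, and let $q\in\cP$. Give $\QQ(B)$ the $q$-adic Gauss absolute value. When we speak of a proportion of its extensions to a finite extension field, they are counted with their local degrees.

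\begin{lemma}\label{lem:local}
Let $a\in F$ and $\delta>0$ satisfy $\partial_B(a)\le\delta$. Let $\theta$ be the proportion of extensions $w$ of the Gauss absolute value with $|a|_w>q^{-1/2}$. Let $\theta'$ be the limit of the proportion of places $v\mid q$ of $L_i$ with $|a_i|_v>1/q$. Then
\[ \theta\le\theta'+\sqrt{8c(B)\delta/\log q}. \]
\end{lemma}
\begin{proof}
Assume $\theta>\theta'$. Call $w$ \emph{large} if $|a|_w>q^{-1/2}$. The integral closure of the Gauss valuation ring in $\QQ(B,a)$ is free of rank $e=[\QQ(B,a):\QQ(B)]$. Choose a basis $b_1,\dots,b_e$ whose first $\theta e$ elements reduce to a basis of $\prod_{w\text{ large}}\cO_w/q$.

Let $U$ have as basis the products of the $b_j$ with the monomials in $B$ of degree at most $\nu$ in each variable. Put $r=\dim U$, and let $\|u\|$ be the largest $q$-adic absolute value of a coordinate of $u$. Let $U'\subseteq U$ be the subspace using only the first $\theta e$ of the $b_j$. For $0\ne u\in U'$ there is a large $w$ with $|u|_w>\|u\|/q$.

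After multiplication by a fixed element of $\ZZ[B]$, the space $U$ has codimension $o(r)$ in a space $U(\nu B+t(B\cup\{a\}))$ with $t$ fixed. Take $s\sim(\theta-\theta')\nu/(2\delta)$. By \eqref{eq:folner}, the space $U''=U\cap a^sU'$ has dimension at least $(\theta-s\delta/\nu-o(1))r$. If $u''=a^su\in U''$ has norm $1$, then $|u''|_w\le1$ for all $w$. Hence $\|u\|\le q^{1+s/2}$.

At a place $v$ of $L_i$ the basis of $U$ is bounded by
\[ \rho_v=\max_j(1,|b_j|_v)\prod_{b\in B}\max(1,|b|_v)^\nu. \]
If $v\mid q$ and $|a|_v\le1/q$, it follows that $|u''|_v\le q^{1-s/2}\rho_v$.

Make a change of basis over $\ZZ_{(q)}$ so that $\dim U''$ basis vectors lie in $U''$. Expand the determinant \eqref{eq:det} at $v\mid q$. Let $r_v$ be the number of $l$ with $|\tau_la|_v>1/q$. Each term has at least $\dim U''-r_v$ factors for which the improved bound holds, and the average of $r_v$ is $(\theta'+o(1))r$. The product formula gives
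\[ \frac s2\Bigl(\theta-\theta'-\frac{s\delta}{\nu}\Bigr)\log q\le\nu c(B)+o(\nu). \]
Substituting the value of $s$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:rigid}
Given $d$ and $\delta>0$, the following holds for all sufficiently large $q\in\cP$. Let $B$ be algebraically independent with $|B|\le d$, and let $\beta$ and the elements of $B$ have height at most $H$. If $q\partial_B(\beta)\le\delta$, then $\sigma_q\beta\in\QQ(B,\beta)$.
\end{proposition}
\begin{proof}
Put $\gamma=\sigma_q\beta$ and $a=\gamma-\beta^q$. Proposition~\ref{prop:growth}(2) gives $\partial_B(\gamma)\le8\delta$, so $\partial_B(a)\le9\delta$. By \eqref{eq:cong} we have $\theta'\le H/\log q$ in Lemma~\ref{lem:local}. Hence $\theta\le1/4$ for large $q$.

We use the standard height $h_B$ on $\ol{\QQ(B)}$, as in Moriwaki \cite{Mor}. The absolute values on $\QQ(B)$ are the Gauss absolute values, the evaluations at points of the unit torus with Haar measure, and the orders along irreducible polynomials weighted by their logarithmic Mahler measures. They satisfy the product formula. If $G(y,B)$ is the irreducible integer polynomial of $\gamma$, then $h_B(\gamma)=m(G)/\deg_yG$, by Gauss's lemma and Jensen's formula.

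The points $(\gamma_i,B_i)$ and their conjugates are Zariski dense in $\{G=0\}$, and $\deg G\le(1+8\delta)\deg_yG$. So Theorem~\ref{thm:zhang} bounds $h_B(\gamma)$ by a constant $C$ depending only on $d,\delta,H$.

Suppose $\gamma$ has a conjugate $\gamma'\ne\gamma$ over $\QQ(B,\beta)$. Then $\gamma'-\beta^q$ is conjugate to $a$. So $|\gamma-\gamma'|_w\le q^{-1/2}$ for at least half of the extensions $w$ of the Gauss absolute value. Therefore
\[ \tfrac14\log q\le h_B(\gamma-\gamma')\le2C+\log2, \]
which is false for large $q$.
\end{proof}

\section{Proof of finite generation}\label{sec:fg}
Fix $\alpha\in F$ with $h(\alpha)\le H$, transcendental over $\QQ$. Write $\alpha_m=\sigma_m\alpha$ for $m\in\Gamma_\cP$. In this section subscripts on $\alpha$ always have this meaning.

\begin{proposition}\label{prop:trdeg}
The field $\QQ(\alpha_m:m\in\Gamma_\cP)$ has finite transcendence degree.
\end{proposition}
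\begin{proof}
Let $\cM$ be the $F$-span of the $d\alpha_m$ in $\Omega_{F/\QQ}$, and suppose that it is infinite-dimensional. Choose $P_0$ as in Proposition~\ref{prop:rate} with $\eps=1/8$. Each $\alpha_q$ with $q\in\cP$ is algebraic over the $\alpha_m$ with $m\in\Gamma_{P_0}$ and $m\le q^C$. Applying this to one prime factor at a time, we get for all $m'\in\Gamma_\cP$
\begin{equation}\label{eq:span}
d\alpha_{m'}\in\sum_{m\in\Gamma_{P_0},\ m\le m'^C}F\,d\alpha_m.
\end{equation}

We first localize so that the growth becomes logarithmic. For $I\subseteq P_0$, the skew polynomial ring $\mathcal R_I=F[\sigma_p:p\in I]$ is a noetherian domain, so it has a skew field of fractions $\mathcal D_I$. Put $\cM_I=\mathcal D_I\otimes_{\mathcal R_I}\cM$. By \eqref{eq:span}, $\dim\cM_{P_0}\le1$. Choose $I$ maximal such that $\cM_I$ is infinite-dimensional over $\mathcal D_I$.

Let $\omega_m$ be the image of $d\alpha_m$ in $\cM_I$, and let $V(X)$ be the $\mathcal D_I$-span of the $\omega_m$ with $m\le X$. Every $\sigma_m$ acts on $\mathcal D_I$ through the coefficients and semilinearly on $\cM_I$, sending $\omega_{m'}$ to $\omega_{mm'}$. Hence
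\begin{equation}\label{eq:mult}
\omega_m\in V(X),\quad\omega_{m'}\in V(X')\quad\Longrightarrow\quad\omega_{mm'}\in V(XX').
\end{equation}
Call $m$ \emph{new} if $\omega_m\notin V(m-1)$. There are infinitely many new numbers, and their divisors are new.

We claim that $\dim V(X)\le C_1\log X$ for some $C_1$ and all $X\ge2$. Let $p,p'\in P_0\setminus I$ be distinct. Since $\cM_{I\cup\{p\}}$ is finite-dimensional, the $d\alpha_{p'^b}$ are dependent over $\mathcal R_{I\cup\{p\}}$. So the $\omega_{p^ap'^b}$ are dependent over $\mathcal D_I$. Take the largest index in such a relation. For every multiple $m\in\Gamma_{P_0}$ of this index, $\omega_m$ is a combination of vectors with smaller indices in $\Gamma_{P_0}$. The same is true of multiples of a prime in $I$. In each remaining $m\in\Gamma_{P_0}$, all exponents but one are bounded by a constant. There are $O(\log X)$ such $m\le X^C$, so the claim follows from \eqref{eq:span}.

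Thus there are at most $C_1\log X$ new numbers up to $X$. Put $\eta=1/(2C_1)$. Call $p\in\cP$ \emph{good} if the interval $(pe^{-\eta},p]$ contains no new number; then $\omega_p\in V(pe^{-\eta})$. By the prime number theorem, the primes in $[m,me^\eta)$ contribute $\eta+o(1)$ to $\lambda$. So the primes up to $X$ that are not good contribute at most $(1/2+o(1))\log X$. Hence the set of good primes has infinite $\lambda$.

Choose $\eps\le1/8$ with $1-4\eps>e^{-\eta}$, and choose a set $P$ of good primes as in Proposition~\ref{prop:rate}. Then
\[ \kappa=\max_{p\in P}\frac{\log p-\eta}{\ell(p)}<1, \]
and \eqref{eq:mult} gives $\omega_m\in V(e^{\kappa\ell(m)})$ for all $m\in\Gamma_P$. By Proposition~\ref{prop:rate}, $\omega_Q\in V(Q^{\kappa+o(1)})$ for all prime powers $Q\in\Gamma_\cP$. So only finitely many prime powers are new. Then only finitely many numbers are new, a contradiction.
\end{proof}

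\begin{proposition}\label{prop:fg}
After removing finitely many primes from $\cP$, the field $E=\QQ(\alpha,\alpha_p:p\in\cP)$ is finitely generated, and $\sigma_qE\subseteq E$ for all $q\in\cP$.
\end{proposition}
\begin{proof}
Let $d$ be the transcendence degree in Proposition~\ref{prop:trdeg}. By Mertens' theorem there is a $C$ such that, for all large $X$, the set $P=\cP\cap[X/C,X)$ has $\lambda(P)\ge10^5(d^2+1)H$.

Among the transcendence bases of $K=\QQ(\alpha_p:p\in P)$ contained in $\{\alpha_p:p\in P\}$, let $B_X$ maximize $[K:\QQ(B_X)]$. The formula for $\vol$ shows that $\partial_{B_X}(\alpha_p)\le d$ for all $p\in P$. Lemma~\ref{lem:contract} gives $\partial_{B_X}(\alpha)\le d$. Since $c(B_X)\le dH$, Proposition~\ref{prop:growth}(1) with $\eps=1/8$ improves this to
\[ \partial_{B_X}(\alpha)\le\delta/X,\qquad\delta=2dC. \]

Remove from $\cP$ the primes that are too small for Propositions~\ref{prop:rigid} and~\ref{prop:growth}(2) with this $\delta$ and with cost $dH$. This does not affect $B_X$ for large $X$. Taking $X=q$ gives $\alpha_q\in\QQ(\alpha,\alpha_p:p<q)$ for all large $q\in\cP$. So $E$ is finitely generated.

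Now fix $p,q\in\cP$. For large $X$, Proposition~\ref{prop:growth}(2) gives $\partial_{B_X}(\alpha_p)\le8p\delta/X\le\delta/q$. Hence $\alpha_{pq}\in\QQ(B_X,\alpha_p)\subseteq E$.
\end{proof}

From now on $d\ge1$ is the transcendence degree of $E$, and $k$ is the algebraic closure of $\QQ$ in $E$. Fix a transcendence basis $x=(x_1,\dots,x_d)$ among the generators of $E$. Its entries have height at most $H$.

\begin{lemma}\label{lem:expand}
There is a $\sigma=\sigma_m$, trivial on $k$, such that
\[ \partial_{\sigma^jx}(x)\le d\,(2d^4)^{-j}\quad\text{for all }j\ge0. \]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:lip}
\partial_x(\sigma_px)\le p^{C},\qquad\partial_{\sigma_px}(x)\le p^{C}\qquad(p\in\cP)
\end{equation}
for some $C$. Fix $P$ as in Proposition~\ref{prop:rate}. By Lemma~\ref{lem:deg}(3), $\partial_x(\sigma_mx)$ grows at most exponentially in $\ell(m)$ for $m\in\Gamma_P$. Proposition~\ref{prop:rate} and Lemma~\ref{lem:deg}(3) then give the first bound. For the second, compute on a model of $E$. We have $M_{\sigma_px}^d\ge1$. Also $p^{O(1)}M_x-M_{\sigma_px}$ is pseudo-effective and both divisors are nef, so $M_x\cdot M_{\sigma_px}^{d-1}\le p^{O(1)}$.

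Let $n$ be any weight with $\partial_n(x)<\infty$, and put $f(m)=\log\partial_n(\sigma_mx)$. By \eqref{eq:lip} and Lemma~\ref{lem:deg}(3), $|f(pm)-f(m)|\le C\log p$. By Lemma~\ref{lem:contract}, for each $m$ the set of $p$ with $f(pm)<f(m)+\log2$ has $\lambda\le10^5H$. Since $\sum_\cP1/p$ diverges, there is a finite set $P'\subseteq\cP$, independent of $n$ and $m$, such that
\[ \sum_{p\in P'}\frac{f(pm)-f(m)}{p}\ge1. \]

Put $s=\sum_{P'}1/p$. Choose $p_1,p_2,\dots$ independently in $P'$, taking $p$ with probability $1/(ps)$. The expectation of $f(p_1\cdots p_j)$ is at least $f(1)+j/s$. The exponents of $p_1\cdots p_j$ differ by $O(\sqrt j)$ on average from those of $m_j=\prod_{P'}p^{\lfloor j/(ps)\rfloor}$. Hence $f(m_j)\ge f(1)+j/s-O(\sqrt j)$, uniformly in $n$.

A suitable power $\sigma$ of some $\sigma_{m_j}$ is therefore trivial on $k$ and satisfies $\partial_n(\sigma x)\ge2d^4\partial_n(x)$ for all such $n$. Iterate this, and use $\partial_{\sigma^jx}(\sigma^jx)=d$.
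\end{proof}

For large $p$, the Gauss valuation of $\QQ(x)$ has exactly one extension $w_\fp$ to $E$ for each prime $\fp\mid p$ of $k$, and it is unramified. It corresponds to the generic point of the fibre at $\fp$ of a model of $E$. Write $\cO_\fp$ for its ring and $\kappa_\fp=\cO_\fp/p$ for its residue field.

\begin{proposition}\label{prop:lift}
For all large $p\in\cP$ and all $\fp\mid p$, the endomorphism $\sigma_p$ preserves $\cO_\fp$ and induces the $p$-th power map on $\kappa_\fp$.
\end{proposition}
\begin{proof}
For large $p$, the $w_\fp$ are also the extensions of the Gauss valuation of $\QQ(\sigma x)$. For the same primes, they are then the extensions of the Gauss valuation of $\QQ(\sigma^jx)$ for every $j$. Indeed, suppose $w$ extends that of $\QQ(\sigma^{j+1}x)$. By induction $w\circ\sigma$ extends that of $\QQ(x)$, so $w$ extends that of $\QQ(\sigma x)$. Each $w_\fp$ has proportion $[k_\fp:\QQ_p]/[k:\QQ]\ge1/[k:\QQ]$.

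Let $\beta$ be one of finitely many generators of $E$ of height at most $H$, and put $a=\sigma_p\beta-\beta^p\in E$. By Lemmas~\ref{lem:deg}(3) and~\ref{lem:expand}, $\partial_{\sigma^jx}(a)\to0$ as $j\to\infty$, while $c(\sigma^jx)\le dH$. Lemma~\ref{lem:local} with $B=\sigma^jx$ gives $\theta\le H/\log p$. For large $p$ this is less than $1/[k:\QQ]$, so $a\in p\cO_\fp$ for all $\fp$. For large $p$ the ring $\cO_\fp$ is a localization of the ring generated by these $\beta$, and the claim follows.
\end{proof}

\section{Proof of the Loxton theorem for heights}\label{sec:torus}
Let $X$ be a smooth projective model of $E$ over $k$, and let $\psi$ be the rational self-map defined by $\sigma$. Put $\Omega=\Omega_{E/k}$. A connection $\nabla$ on $\Omega$ is \emph{invariant} under an endomorphism $\tau$ of $E$ if $\nabla(\tau\omega)=\tau(\nabla\omega)$ for all $\omega$.

For $p$ as in Proposition~\ref{prop:lift}, $\sigma_p$ is divisible by $p$ on $\Omega_{\cO_\fp}$. Reducing $\sigma_p/p$ gives a $p$-linear map
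\[ \xi\colon\Omega_{\kappa_\fp}\to\Omega_{\kappa_\fp},\qquad\xi(dg)=g^{p-1}dg+d\Bigl(\frac{\sigma_pg-g^p}{p}\Bigr). \]
Its values are closed forms, and $\mathsf C\circ\xi$ is the identity, where $\mathsf C$ is the Cartier operator. The forms $\eta_j=\xi(dx_j)$ are a basis, since $\mathsf C(\eta_1\wedge\dots\wedge\eta_d)=dx_1\wedge\dots\wedge dx_d\ne0$. Let $\nabla_\fp$ be the connection for which they are horizontal. It is integrable and torsion-free, it has zero $p$-curvature, and its horizontal forms are the image of $\xi$.

\begin{proposition}\label{prop:connection}
There is an integrable torsion-free connection $\nabla$ on $\Omega$ which is invariant under every $\sigma_m$ and reduces to $\nabla_\fp$ for all large $p\in\cP$ and all $\fp\mid p$.
\end{proposition}
\begin{proof}
Fix a prime $q$ as in Proposition~\ref{prop:lift} which splits completely in $k$, so that $\sigma_q$ is trivial on $k$. At most one connection is invariant under $\sigma_q$. Indeed, the difference of two is a linear map $\Theta\colon\Omega\to\Omega\otimes\Omega$ commuting with $\sigma_q$. At a prime above $q$, the map $\sigma_q$ raises valuations by exactly $1$ on $\Omega$ and by exactly $2$ on $\Omega\otimes\Omega$. Hence $\Theta=0$. Invariance is an affine-linear condition over $k$. So uniqueness persists over $\ol k$, and an invariant connection over $\ol k$ is defined over $k$.

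For large $p\in\cP$, the maps $\sigma$ and $\sigma_q$ preserve $\cO_\fp$ and commute with $\xi$. So $\nabla_\fp$ is invariant under both. Let $\Gamma$ be the vector of the $d^3$ Christoffel symbols of $\nabla_\fp$ in the basis $dx_j$. Invariance under $\sigma$ reads
\[ \sigma\Gamma=A\Gamma+b, \]
where $A$ and $b$ are the reductions of a fixed matrix and a fixed vector over $E$. Compute degrees in $\kappa_\fp$ over the residue field $\FF_\fp$ of $\fp$. For large $p$, the degrees of the entries of $A$ and $b$ are bounded. Also $\partial_{\sigma x}(x)$ has the same value as in characteristic zero, which is at most $1/(2d^3)$. Let $\Delta$ be the largest value of $\partial_x$ on an entry of $\Gamma$. For each entry $g$, Lemma~\ref{lem:deg} gives
\[ \partial_x(g)=\partial_{\sigma x}(\sigma g)\le\partial_x(\sigma g)\,\partial_{\sigma x}(x)\le\frac{d^3\Delta+O(1)}{2d^3}. \]
So $\Delta$ is bounded independently of $\fp$.

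Write $E=k(x)[y]$. Taking traces shows that each entry of $\Gamma$ has the form $\sum g_jy^j$, with $g_j\in\FF_\fp(x)$ of bounded degree. The coefficient lists of such expressions which define a connection invariant under $\sigma$ and $\sigma_q$ form a constructible set over a localization of the ring of integers of $k$. This set has points modulo infinitely many primes, so it has a point over $\ol k$. That point defines an invariant connection $\nabla$, which is unique and defined over $k$. The constructible subset defining a connection other than $\nabla$ has no point over $\ol k$, so it has none modulo large $\fp$. Hence $\nabla$ reduces to $\nabla_\fp$. In particular it is integrable and torsion-free.

Finally, transporting $\nabla$ by $\sigma_m$ gives a connection that is again invariant under $\sigma_q$. So it equals $\nabla$.
\end{proof}

\begin{lemma}\label{lem:algebraic}
The horizontal forms of $\nabla$ in $\Omega\otimes_E\ol E$ form a $\ol\QQ$-vector space $W$ of dimension $d$. They are closed and span $\Omega\otimes_E\ol E$.
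\end{lemma}
\begin{proof}
Lemma~\ref{lem:expand} gives $M_x\cdot M_{\sigma^jx}^{d-1}\le2^{-j}(\deg\psi)^jM_x^d$. As $M_x$ is big and nef, the $(d-1)$-st dynamical degree of $\psi$ is at most $(\deg\psi)/2$. By Theorem~\ref{thm:dnt}, some iterate $\psi^l$ has a repelling fixed point $o$ at which $\nabla$ is regular. This point is an isolated fixed point, so it is algebraic.

Near $o$ there are holomorphic coordinates $z_1,\dots,z_d$ vanishing at $o$ whose differentials are horizontal. By invariance, $\psi^l$ is an expanding linear map $J$ in these coordinates. The inverse chart $\phi$ satisfies $\phi=\psi^{lj}\circ\phi\circ J^{-j}$ for all $j$, so it extends meromorphically to $\CC^d$. The coefficients of the $dz_j$, composed with $\phi$, are the entries of $(d\phi)^{-1}$, so they extend as well. Since the complement of $\cP$ has finite $\lambda$, Theorem~\ref{thm:bost} applies.
\end{proof}

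Let $E'$ be the finite extension of $E\ol\QQ$ generated by the coefficients of the forms in $W$.

\begin{proposition}\label{prop:torus}
There are a prime $p\in\cP$, an extension $\sigma'$ of $\sigma_p$ to $E'$, and algebraically independent $t_1,\dots,t_d\in E'$ such that $\sigma't_j=t_j^p$.
\end{proposition}
\begin{proof}
Choose a smooth projective model $X'$ of $E'$ on which the poles of $W$ lie in a simple normal crossings divisor. Let $k'\supseteq k$ be a number field over which $X'$, a basis $\omega_1,\dots,\omega_d$ of $W$, and the Albanese map $f\colon X'\to A$ are defined. Let $p\in\cP$ be large and completely split in $k'$.

Let $E^h\subseteq\ol E$ be the henselization of $k'(X')$ at the generic point of one fibre above $p$. It is unramified over $E$, so $\sigma_p$ extends to a lift of Frobenius $\sigma'$ on $E^h$. The algebraic numbers in $E^h$ lie in $\QQ_p$ and are fixed by $\sigma'$. So $\sigma'$ extends $\ol\QQ$-linearly to $E^h\ol\QQ$. It preserves $W$ by Proposition~\ref{prop:connection}, and hence it preserves $E'$.

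\emph{Step 1: $A=0$.} Let $g=\dim A$. The rational self-map of $X'$ defined by $\sigma'$ induces an endomorphism $\pi$ of $A$, with $\sigma'(f)=\pi\circ f+\text{constant}$. The reduction of $\sigma'(f)$ is the composite of the reduction of $f$ with Frobenius. For large $p$ the image of the reduction of $f$ generates the reduction of $A$. So $\pi$ reduces to Frobenius, and $\deg\pi=p^g$.

Now fix a basis of the regular $1$-forms on $X'$, independently of $p$. For large $p$, its coefficients with respect to the $dx_j$ are integral over the Gauss valuation ring of $\QQ(x)$, and the basis stays linearly independent at every place above $p$. Since $d\sigma_px_j\in p\,\Omega_{\cO_\fp}$ for every $\fp\mid p$, the matrix of $\pi^*$ in this basis is divisible by $p$ at every place of $\ol\QQ$ above $p$. Hence $p^{2g}$ divides $|\det\pi^*|^2=\deg\pi=p^g$, and $g=0$.

\emph{Step 2: the forms in $W$ have simple poles.} We have $\sigma'\omega_j=p\sum_la_{jl}\omega_l$ with constants $a_{jl}\in\ZZ_p$. Reducing and applying $\mathsf C\circ\xi=\mathrm{id}$ gives
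\[ \ol\omega_j=\mathsf C\Bigl(\sum_l\ol a_{jl}\ol\omega_l\Bigr). \]
The form in brackets has poles of order less than $p$. If $z$ is a local equation of the polar divisor, then $\mathsf C(z^p\omega)=z\,\mathsf C(\omega)$, and $\mathsf C$ preserves regular forms. So $\ol\omega_j$ has simple poles. As $p$ is large, so does $\omega_j$.

\emph{Step 3: the coordinates.} A closed form with simple poles has constant residues, and its residue divisor is homologically trivial. Since $A=0$, this divisor is a $\ol\QQ$-combination of principal divisors, and there are no nonzero regular $1$-forms. So $W$ lies in the image of the map
\[ d\log\colon(E'^\times/\ol\QQ^\times)\otimes\ol\QQ\to\Omega_{E'}, \]
which is injective. Let $\mathcal T\subseteq E'^\times/\ol\QQ^\times$ be the smallest saturated subgroup whose span contains $W$. It is finitely generated, and it is stable under every $\sigma'$ as above. Let $u_1,\dots,u_r\in E'^\times$ represent a basis of $\mathcal T$.

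Enlarge $k'$ so that the $u_j$ are defined over it. Choose $p$ again, so large that their reductions are multiplicatively independent modulo constants. Then $\sigma'u_j$ is a constant times a monomial in the $u_l$, and it is congruent to $u_j^p$. So $\sigma'u_j=c_ju_j^p$ with $c_j\in\ol\QQ^\times$. The forms $d\log u_j$ span $\Omega_{E'}$, so we may assume that $u_1,\dots,u_d$ are algebraically independent. Put $t_j=c_j^{1/(p-1)}u_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first allow arbitrary roots of unity. If the assertion fails for some $H\ge1$ and $\Lambda$, choose $N_i$ with $\lambda(N_i)\le\Lambda$ and $\alpha^{(i)}\in\QQ(\zeta_{N_i})$ of height at most $H$ such that $\alpha^{(i)}$ is not a quotient of two sums of at most $i$ roots of unity. Let $\alpha\in F$ be the corresponding element. It is transcendental, since otherwise $\alpha^{(i)}$ would be constant for most $i$.

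Embed $\ol E$ over $E$ in the ultrapower of $\ol\QQ$, and let $t$ be one of the elements $t_j$ of Proposition~\ref{prop:torus}. It satisfies an irreducible equation $G(t,x)=0$ with integer coefficients. Applying $\sigma'^l$ gives
\[ G(t^{p^l},\sigma_p^lx)=0\qquad(l\ge0). \]
The entries of $\sigma_p^lx$ are algebraically independent and have height at most $H$. So $p^lh(t)$ is bounded in $l$, and $h(t)=0$. The components of $t$ have bounded degree over $\Qc$. By Theorem~\ref{thm:az}, they are roots of unity for most $i$.

Let $V\subseteq\BG^d\times\mathbb A^1$ be the Zariski closure over $\Qc$ of the point $(t_1,\dots,t_d,\alpha)$. Its projection to $\BG^d$ has finite degree. The components of this point belong to $V(\Qc)$ and lie above torsion points. For most $i$ they lie in any prescribed nonempty open subset of $V$. By Theorem~\ref{thm:dz}(2), there is a single $R\in\Qc(y_1,\dots,y_d)$ such that, for most $i$, the number $\alpha^{(i)}$ is the value of $R$ at a torsion point where its denominator does not vanish. Write $R$ as a quotient of polynomials over $\ZZ[\UU]$. This expresses $\alpha^{(i)}$ as a quotient of two sums of boundedly many roots of unity, a contradiction.

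It remains to move the roots of unity into $\QQ(\zeta_N)$. Suppose $\alpha=a/b$, where $a$ and $b$ are short sums in $\QQ(\zeta_M)$ and $N\mid M$. For a prime $p$, the field $\QQ(\zeta_{pN'})$ has a power basis over $\QQ(\zeta_{N'})$, generated by $\zeta_{pN'}$ if $p\mid N'$ and by $\zeta_p$ otherwise. The coefficient of $1$ in this basis sends each root of unity to a root of unity or to $0$. Composing such maps gives a nonzero $\QQ(\zeta_N)$-linear map $\varphi\colon\QQ(\zeta_M)\to\QQ(\zeta_N)$ with the same property. Choose a root of unity $\zeta\in\QQ(\zeta_M)$ with $\varphi(\zeta b)\ne0$. Then $\alpha=\varphi(\zeta a)/\varphi(\zeta b)$.
\end{proof}

\section{Proof of results on varieties and the Northcott property}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm:varieties}]
Write $k=\QQ(\vartheta)$. Normalize a point of $Z(H,\Lambda)$ so that one coordinate is $1$. Each coordinate has the form $\sum_{j<e}a_j\vartheta^j$, where $e=[k(\zeta_N):\QQ(\zeta_N)]$ and $a_j\in\QQ(\zeta_N)$. Solving the Vandermonde system given by the conjugates of $\vartheta$ bounds $h(a_j)$ in terms of $H$ and $\vartheta$.

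By Theorem~\ref{thm:main}, there are finitely many rational maps from tori to $\PP^r$ such that every point of $Z(H,\Lambda)$ is a value of one of them at a torsion point. For each map, the Zariski closure of the torsion points used is a finite union of torsion cosets, by Theorem~\ref{thm:dz}(1). Each component of this closure meets the domain of the map and is sent into $Z$. Parametrizing the components by tori gives the $\rho_j$. If $Z$ contains no rational curve, every $\rho_j$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unirational}]
If $Z(H,\Lambda)$ is Zariski dense, one of the maps $\rho_j$ is dominant. Conversely, a dominant map $\BG^d\dashrightarrow Z$ over $\kc$ is defined over some $k(\zeta_M)$. Its values at torsion points of $2$-power order are Zariski dense and have bounded height. They are defined over the fields $k(\zeta_{2^jM})$, and $\lambda(2^jM)\le\lambda(2M)$.
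\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:northcott}]
Suppose infinitely many roots of unity have degree at most $D$ over $L$. The coefficients of their minimal polynomials over $L$ form an infinite set of bounded height, so the Northcott property fails.

Conversely, suppose it fails. Every element of $L$ lies in some $\QQ(\zeta_N)$ with $\lambda(N)\le\lambda(P)$. By Theorem~\ref{thm:main}, there are $R\in\Qc(\BG^d)$ and torsion points $s_i$ such that the $R(s_i)$ are distinct elements of $L$. Choose these data with $d$ minimal. By Theorem~\ref{thm:dz}(1), every proper closed subset of $\BG^d$ contains only finitely many $s_i$. Also $R$ is not invariant under any nontrivial subtorus.

Let $k_0$ be a number field over which $R$ is defined. If $\tau$ is an automorphism of $\ol\QQ$ fixing $k_0(R(s_i))$, then $(s_i,\tau s_i)$ is a torsion point of the variety $R(s)=R(s')$. So it lies on one of finitely many torsion cosets contained in that variety. For large $i$ this coset must project onto both factors. Its fibres over the first factor are finite, since otherwise $R$ would be invariant under a nontrivial subtorus. The number of possible points $\tau s_i$ is therefore bounded. Hence the coordinates of the $s_i$ are infinitely many roots of unity of bounded degree over $L$.
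\end{proof}

\end{document}
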